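\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ccA}{\mathcal{A}}
\newcommand{\ccG}{\mathcal{G}}
\newcommand{\ccK}{\mathcal{K}}
\newcommand{\ccL}{\mathcal{L}}
\newcommand{\ccO}{\mathcal{O}}
\newcommand{\ffC}{\mathfrak{C}}
\newcommand{\ffG}{\mathfrak{G}}
\newcommand{\ffP}{\mathfrak{P}}
\newcommand{\ffR}{\mathfrak{R}}
\newcommand{\ffS}{\mathfrak{S}}
\newcommand{\ffT}{\mathfrak{T}}
\newcommand{\ffZ}{\mathfrak{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\rder}{\mathbf{R}}
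\newcommand{\RM}{\bbR\overline{\mathcal{M}}}
\newcommand{\RSec}{\bbR\underline{\mathrm{Sec}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\title{Derived degenerations and blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the degeneration formula for stable maps to a filtration of the derived structure sheaf. This gives a degeneration formula in permutation-equivariant quantum $K$-theory in every genus. As an application, we prove that the $K$-theoretic invariants of a blow-up, or of a smoothing of two transverse varieties, are universal integer combinations of invariants of the original varieties.
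\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

{\bf Statements of the main results.}
Kern, Mann, Manolache and Picciotto \cite{KMMP} proposed proving identities between virtual objects by local computations with derived structure sheaves, and did so for stable maps and quasi-maps to $\bbP^r$. We apply this method to arbitrary targets. We first prove a degeneration formula for derived structure sheaves, and then remove the relative invariants from it.

Let $W\to B$ be a flat projective morphism from a smooth variety to a smooth connected curve. Assume that it is smooth away from $0\in B$, and that $W_0=Y_1\cup_D Y_2$ is reduced, with $Y_1$ and $Y_2$ smooth and meeting transversally along $D$. We call this a \emph{double point degeneration}.

For a smooth pair $(Y,D)$ we consider Li's relative stable maps with possibly disconnected source. We \emph{label} each contact point of order $m$ by an integer $a$ with $0\leq a<m$. The resulting stack has a derived enhancement $\RM(Y/D)$ and an evaluation map
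\[
\ev:\RM(Y/D)\to \Sym D^\sharp,\qquad D^\sharp\coloneqq D\times\{(m,a): 0\leq a<m\},
\]
where $\Sym$ is the union of the stacky symmetric powers. It carries the divisor $\partial$ where the target is expanded, and the line bundle
\[
\ccL\coloneqq\bigotimes_{p}L_p^{\otimes a_p}.
\]
Here $p$ runs over the contact points and $L_p$ is the cotangent line of the source.

\begin{theorem}\label{thm:deg}
Li's stack of stable maps to expansions of $W$ has a derived enhancement $\RM(W/B)$, whose fibre over $b\neq0$ is the derived stack of stable maps $\RM(W_b)$. Fix the genus, the markings and the curve class, and let $\RM(W_0)$ be the derived fibre over $0$.
\begin{enumerate}
\item There is a gluing morphism
\[
\gl:\bbR G\coloneqq\RM(Y_1/D)\times^h_{\Sym D^\sharp}\RM(Y_2/D)\to\RM(W_0)
\]
and a finite filtration of the derived structure sheaf with
\[
\gr\ccO_{\RM(W_0)}\simeq \gl_*\bigl(\ccL(-\partial)\boxtimes\ccL\bigr).
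\]
\item Consequently, for every perfect complex $F$ on $\RM(W/B)$ and every $b\neq 0$,
\[
\chi\bigl(\RM(W_b),F\bigr)=\chi\bigl(\bbR G,\ \gl^*F\otimes(\ccL(-\partial)\boxtimes\ccL)\bigr).
\]
\end{enumerate}
\end{theorem}

Thus Li's multiplicity $m$ at a node is replaced by $1+LL'+\dots+(LL')^{m-1}$, where $L$ and $L'$ are the two cotangent lines. No rubber terms appear.

For the second theorem, let $X$ be smooth and projective. An \emph{input} on $X$ is a list $\bF=(F_1,\dots,F_h)$ of perfect complexes on $X\times B\Gm$. We use $n_i$ unordered markings of colour $i$, and write $\bF^{\boxtimes}$ for the tensor product over all markings of the complexes $(\ev,L)^*F_i$. Put
\[
\sZ(X,\bF)\coloneqq\sum_{g,\beta,\bn}\lambda^{2g-2}Q^\beta s^{\bn}\,\chi\bigl(\RM_{g,\bn}(X,\beta),\bF^\boxtimes\bigr).
\]
The coefficient of $s_1\cdots s_h$ gives the disconnected descendant invariants of \cite{Lee}. The other coefficients give permutation-equivariant invariants.

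Let $Z\subset X$ be a smooth closed subvariety. A \emph{descendant series} on $Z$ is a sum
\[
\Phi=\sum_{j,\gamma,\bn}\lambda^jQ^\gamma s^{\bn}\,\Phi_{j,\gamma,\bn},\qquad
\Phi_{j,\gamma,\bn}\in\bigoplus_{k\leq k_0}K\bigl(\Sym^k(Z\times B\Gm)\bigr).
\]
Here $\gamma$ is an effective class on $Z$, and $j$ is bounded below for each $(\gamma,\bn)$. We define $\sZ(X,\bF\,|\,\Phi)$, linearly in $\Phi$, by adding $k$ unordered markings and inserting the push-forward of $\Phi$ there. All $K$-groups have integer coefficients.

\begin{theorem}\label{thm:main}
Fix an integer $d\geq0$.
\begin{enumerate}
\item Let $\varpi:\tX\to X$ be the blow-up along $Z$, with exceptional divisor $\jmath:E\to\tX$. Let $\bF$ and $\bF'$ be inputs on $X$ and $E$, and let $e\in\bbZ$. There is a descendant series $\Phi$ on $Z$, depending only on $(Z,N_{Z/X},\bF|_Z,\bF',e,d)$, such that
\[
\sZ_e\bigl(\tX,(\varpi^*\bF,\jmath_*\bF')\bigr)=\sZ(X,\bF\,|\,\Phi)
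\]
in all genera and in all classes of $H$-degree at most $d$. Here $H$ is any ample divisor on $X$ with $\varpi^*H-E$ nef, and $\sZ_e$ is the sum over the classes $\widetilde\beta$ with $E\cdot\widetilde\beta=e$, weighted by $Q^{\varpi_*\widetilde\beta}$.
\item Let $W\to B$ be a double point degeneration and $\bF$ an input on $W$. There is a descendant series $\Psi$ on $D\sqcup D$, depending only on $(D,N_{D/Y_1},\bF|_D,d)$, such that for $b\neq0$
\[
\sZ(W_b,\bF)=\sZ(Y_1\sqcup Y_2,\bF\,|\,\Psi)
\]
in all genera and in all classes of $H_2(W,\bbZ)$ of $H$-degree at most $d$. Here $H$ is any relatively ample divisor with $H|_{Y_i}-D$ nef for $i=1,2$.
\end{enumerate}
\end{theorem}

There is no positivity assumption on the varieties or on the normal bundles, and no K\"unneth formula is assumed for their $K$-theory. The classes $\varpi^*F$ and $\jmath_*F'$ span $K(\tX)$, so part (1) covers all descendant insertions.

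\medskip
{\bf Outline of the paper.}
Conventions are fixed in \S\ref{sec:notation}. In \S\ref{sec:expanded} we present Li's stacks as moduli of sections over a classical stack with explicit local equations (Proposition \ref{prop:local}). In \S\ref{sec:deg} we prove Theorem \ref{thm:deg}. In \S\ref{sec:push} we prove a push-forward formula which separates the connected components of the source (Theorem \ref{thm:product}). In \S\ref{sec:desc} we replace contact conditions by descendants (Theorem \ref{thm:corr}), and in \S\ref{sec:main} we deduce Theorem \ref{thm:main}.

\medskip
{\bf Historical note.}
The cohomological degeneration formula is due to Li--Ruan \cite{LR}, Ionel--Parker \cite{IP} and, in algebraic geometry, J.~Li \cite{Li1,Li2}. We use Li's moduli spaces, and our divisors $\Delta_j$ are sums of his divisors of splitting types. The idea of working over a stack of maps to a universal target comes from \cite{ACFW,AMW}.

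Quantum $K$-theory was introduced by Givental \cite{Giv} and Lee \cite{Lee}. Their splitting axiom involves an alternating sum over chains of rational curves. The same kind of sum appears as the glue matrix in the $K$-theoretic degeneration formulas for sheaves and for quasi-maps with fixed domain, due to Okounkov \cite{Ok} and Qu \cite{Qu}. Our twist by $\ccO(-\partial)$ is another form of that correction. Contact orders do not occur in those theories. For $K$-theoretic logarithmic invariants, Chou--Herr--Lee \cite{CHL} proved a product formula, and the double ramification class is studied in \cite{DR}. We are not aware of an earlier $K$-theoretic degeneration formula for stable maps.

In cohomology, contact conditions were traded for descendants by Maulik--Pandharipande \cite{MP} and, for blow-ups, by Hu--Li--Ruan \cite{HLR}. Theorem \ref{thm:corr} follows their strategy, using jets as in Gathmann \cite{Ga}. Their arguments rely on dimension constraints, which $K$-theory lacks. Theorem \ref{thm:product} lets us do without them. Givental \cite{GivIX} expresses the $K$-theoretic invariants of one variety through cohomological ones. Our formulas do not pass through cohomology, and this is why they hold over $\bbZ$.

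\medskip
{\bf Further directions.}
We do not treat degenerations with triple points; see \cite{MR} for recent results in cohomology. The series $\Phi$ and $\Psi$ are obtained by a recursion from relative invariants of projective bundles over $Z$ and $D$, and we have no closed formula for them. In particular, Theorem \ref{thm:main} is not a direct sum decomposition of the kind Iritani \cite{Ir} proved for quantum cohomology.

\section{Notation}\label{sec:notation}

\begin{itemize}
\item The ground field is $\bbC$. Varieties may be disconnected.
\item Source curves may be disconnected or empty, and $g=1-\chi(\ccO_C)$. Markings are coloured, and unordered within each colour. Contact points are unordered and are not called markings.
\item A prefix $\bbR$ indicates a derived stack. Pull-backs, tensor products and push-forwards of complexes are derived. The derived stack of stable maps $\RM(X)$ is that of \cite{STV}.
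\item We put $\Sym^kS=[S^k/S_k]$ and $\Sym S=\bigsqcup_k\Sym^kS$.
\item $K(S)$ is the Grothendieck group of perfect complexes. A \emph{correspondence} $S\to T$ between smooth proper Deligne--Mumford stacks is a class in $K(S\times T)$. Correspondences are composed by convolution.
\item For a perfect complex $\ccK$ on $S\times T$, let $\Sym\ccK$ be the push-forward of the box powers of $\ccK$ along $\Sym(S\times T)\to\Sym S\times\Sym T$. This operation respects convolution. A finite filtration of $\ccK$ induces equivariant filtrations of its box powers, so $[\Sym\ccK]=[\Sym\gr\ccK]$.
\end{itemize}

We use three standard facts. Push-forward along a proper morphism of Deligne--Mumford type satisfies derived base change. Push-forward along a proper morphism from a quasi-smooth Deligne--Mumford stack to a smooth one preserves perfect complexes. An \'etale morphism which is fully faithful on groupoids of $\bbC$-points is an open immersion.

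\section{Derived moduli of expanded maps}\label{sec:expanded}

\subsection{Expansions}
We recall the constructions of \cite{Li1,ACFW}. Let $\ccA=[\bbA^2/\Gm]$, with coordinates $x,y$ of weights $1,-1$, and view it over $\bbA^1$ through $t=xy$. Near $0$, choose an \'etale coordinate $t$ on $B$. The equations $y$ of $Y_1$ and $x$ of $Y_2$ define a smooth morphism $W\to\ccA_B\coloneqq\ccA\times_{\bbA^1}B$.

The expansion $\ccA[k]\to\bbA^{k+1}$ is glued from the charts
\[
[\{x_jy_j=t_j\}/\Gm],\qquad j=0,\dots,k,
\]
by $x_{j+1}=y_j^{-1}$. It maps to $\ccA$ by $x=t_0\cdots t_{j-1}x_j$ and $y=y_jt_{j+1}\cdots t_k$. Its fibres are chains, which we read from left to right, and the inner components of a fibre are its \emph{bubbles}. The points $x_j=y_j=0$ are its \emph{singular points}. Their complement is \'etale over $\bbA^{k+1}$, since it consists of free open orbits in each fibre. Pulling back along $W\to\ccA$ gives the expansions of $W$.

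Let $\ffT_k$ be the quotient of $\bbA^{k+1}$ by the subtorus preserving $t=t_0\cdots t_k$. The stacks $\ffT_k$ form a representable \'etale cover of the stack $\ffT$ of expansions. The fibre of $\ffT_k\to\ffT$ over an expansion is the set of increasing numberings of its singular points by elements of $\{0,\dots,k\}$.

A smooth pair $(Y,D)$ has a smooth morphism to $\ccA^+=[\bbA^1/\Gm]$. The expansion $\ccA^+[k]$ is the left half of $\ccA[k]$ over $t_k=0$, with \emph{boundary} $x_k=0$. It lives over $\ffT_k^+=[\bbA^k/\Gm^k]$, and these stacks cover the stack $\ffT^+$ of expanded pairs in the same way. The divisor $\partial\subset\ffT^+$ is given by $t_0\cdots t_{k-1}=0$. We have
\begin{equation}\label{eq:split}
\{t_j=0\}\simeq\ffT^+_j\times\ffT^+_{k-j}\quad\text{in }\ffT_k.
\end{equation}
Over this locus, $\ccA[k]$ is the union of $\ccA^+[j]$ and $\ccA^+[k-j]$ along $B\Gm$.

\subsection{Local equations}

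\begin{definition}\label{def:predef}
Let $C\to S$ be a family of marked nodal curves. A map $f$ from $C$ to an expansion of $\ccA$ is \emph{predeformable} if every point over a singular point is a node, at which there are formal coordinates $uv=q$, with $q$ a function on $S$, and a trivialization of the $\Gm$-torsor such that
\begin{equation}\label{eq:normal}
x_j=u^m,\qquad y_j=\epsilon v^m.
\end{equation}
Here $m\geq1$ and $\epsilon$ is a unit on $S$. We call these nodes \emph{special}. For an expansion of $\ccA^+$, we are also given contact points $p$ in the smooth locus, disjoint from each other and from the markings, and we require the boundary to pull back to $\sum m_pp$.
\end{definition}

This is Li's condition. It defines classical Artin stacks $\ffP\to\ffT$ and $\ffP^+\to\ffT^+$, locally of finite type \cite{Li1,AMW}. They are not normal in general.

\begin{proposition}\label{prop:local}
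Let $f_0$ be a $\bbC$-point of $\ffP$ or $\ffP^+$. Let $e$ run over its special nodes, where $e$ has order $m_e$ and lies over the singular point $j(e)$. Fix a deformation of the pointed curve and of the $t_j$ over an Artin local ring $R$, together with coordinates $u_ev_e=q_e$. Then:
\begin{enumerate}
\item The predeformable deformations of $f_0$ have no non-trivial automorphisms. They correspond bijectively to the tuples of units $\epsilon_e\in R$ which lift those of $f_0$ and satisfy $\epsilon_eq_e^{m_e}=t_{j(e)}$.
\item A versal deformation ring of $f_0$ is
\[
\bbC[[t_j,q_e,z_1,z_2,\dots]]/(q_e^{m_e}-t_{j(e)}),
\]
with finitely many further variables $z_i$.
\end{enumerate}
In particular, $\ffP\to\ffT$ and $\ffP^+\to\ffT^+$ are flat local complete intersections.
\end{proposition}

\begin{proof}
Away from the special nodes and contact points, the target is \'etale over the base, so $f_0$ deforms uniquely. Near a contact point, the map is determined by the Cartier divisor $m_pp$. By formal gluing \cite{MB}, it remains to deform $f_0$ over $A=R[[u,v]]/(uv-q)$ at each special node.

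Any other coordinates, with the branches in the same order, have the form $\alpha u,\alpha'v$, with $\alpha,\alpha'\in A^\times$ and $\alpha\alpha'\in R^\times$ \cite[\S2]{Kato}. After a change of trivialization, \eqref{eq:normal} therefore holds in the chosen coordinates. An isomorphism between the maps with parameters $\epsilon$ and $\epsilon'$ is a unit
\[
\phi=c_0+\sum_{i>0}c_iu^i+\sum_{i>0}c'_iv^i
\]
with $\phi u^m=u^m$ and $\epsilon v^m=\phi\epsilon'v^m$. In $A[u^{-1}]=R((u))$, the first equation gives $c_0=1$ and $c_i=0$. In $R((v))$, the second gives $c_0=\epsilon/\epsilon'$ and $c'_i=0$. Hence $\phi=1$ and $\epsilon=\epsilon'$, which proves (1).

The $q_e$ are part of a coordinate system on a versal deformation of the curve. Replacing $q_e$ by $\epsilon_e^{1/m_e}q_e$ gives (2).
\end{proof}

\subsection{Derived structure}
Let $\pi:\ffC\to S$ be a family of nodal curves and let $\ffZ\to\ffC$ be smooth and quasi-projective. By \cite[\S3]{KMMP}, the sections of $\ffZ$ form a derived stack $\RSec_S(\ffZ/\ffC)$. It commutes with base change, its truncation is the classical stack of sections, and its tangent complex over $S$ is $\rder\pi_*\ev^*T_{\ffZ/\ffC}$.

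\begin{lemma}\label{lem:sections}
\leavevmode
\begin{enumerate}
\item Suppose that $\ffC$ is obtained by gluing $\ffC_1$ and $\ffC_2$ along a subscheme $\Sigma$ of their smooth loci which is finite \'etale over $S$. Then
\[
\RSec_S(\ffZ/\ffC)\simeq\RSec_S(\ffZ/\ffC_1)\times^h_{\RSec_S(\ffZ/\Sigma)}\RSec_S(\ffZ/\ffC_2).
\]
\item Suppose that $\ffC'\to\ffC$ contracts chains of rational curves. Then pulling back sections is an open immersion, whose image consists of the sections which are constant on these chains.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are clear on $\bbC$-points. The natural morphisms are \'etale by the formula for the tangent complex. In (1) one uses the normalization sequence, and in (2) the fact that $\ccO_{\ffC'}$ pushes forward to $\ccO_\ffC$.
\end{proof}

A \emph{trivial cylinder} is an unmarked rational component which covers a fibre of a bubble and is totally ramified over its two ends. A predeformable map to an expansion of $W$ or $Y$ is \emph{stable} if its contracted components are stable and every bubble contains a component which is not a trivial cylinder.

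\begin{definition}
We define $\RM(W/B)$ as the stable locus in $\RSec_{\ffP_B}(\ffC\times_{\ccA_B}W/\ffC)$, where $\ffP_B=\ffP\times_{\bbA^1}B$. We define $\RM(Y/D)$ as the finite \'etale cover of the stable locus in $\RSec_{\ffP^+}(\ffC\times_{\ccA^+}Y/\ffC)$ given by the choice of the labels $a_p$.
\end{definition}

By Proposition \ref{prop:local}, these stacks are quasi-smooth over $B$ and over $\bbC$ respectively. Over $b\neq0$, the stack $\ffP$ is the stack of prestable curves, so we recover $\RM(W_b)$. Apart from the labels, the truncations are Li's stacks. For fixed genus, markings and curve class, they are proper Deligne--Mumford stacks over $B$ and over $\bbC$ \cite{Li1}. Li imposes connectedness conditions on the source, but these are not used in the proof of properness.

\section{Degeneration of the structure sheaf}\label{sec:deg}

\subsection{A filtration on the universal stack}
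Fix $k$ and work on a quasi-compact open substack of $\ffP\times_\ffT\ffT_k$. Let $\Delta_j$ be the divisor $t_j=0$. It is Cartier by flatness. Let $\ffG_j\subset\Delta_j$ be the closed substack where all the nodes over the $j$-th singular point persist. In the notation of Proposition \ref{prop:local}, its ideal $I_j$ is generated by the $q_e$ with $j(e)=j$, and it is nilpotent.

\begin{lemma}\label{lem:glue}
\leavevmode
\begin{enumerate}
\item Cutting at these nodes identifies $\ffG_j$ with an open substack of the stack of the following data: two predeformable maps, to $\ccA^+[j]$ and $\ccA^+[k-j]$; a bijection between their contact points which preserves the orders; and isomorphisms between the corresponding evaluations in $B\Gm$.
\item Let $L_e$ and $L'_e$ be the cotangent lines at the node $e$. Then
\[
\gr_{I_j}\ccO_{\Delta_j}\simeq\bigotimes_{j(e)=j}\ \bigoplus_{a=0}^{m_e-1}(L_e\otimes L'_e)^{\otimes a}.
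\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) When $q_e=0$, the normal form \eqref{eq:normal} sends the two branches to the two halves in \eqref{eq:split}, each with contact order $m_e$. Conversely, gluing two such maps gives $x_j=\alpha(u)u^m$ and $y_j=\alpha'(v)v^m$ on $uv=0$, with $\alpha$ and $\alpha'$ units. Change the trivialization by the unit which equals $\alpha(u)$ on the first branch and $\alpha(0)\alpha'(0)/\alpha'(v)$ on the second. This gives \eqref{eq:normal} with $\epsilon=\alpha(0)\alpha'(0)$.

(2) In the stack of curves, the locus where $e$ persists has conormal line $L_e\otimes L'_e$. So the symmetric algebra of $\bigoplus_eL_e\otimes L'_e$ surjects onto $\gr_{I_j}\ccO_{\Delta_j}$. By Proposition \ref{prop:local}, the only equations of $\Delta_j$ involving these $q_e$ are $q_e^{m_e}=0$. This identifies the kernel.
\end{proof}

The ideals $\ccO(-\Delta_0-\dots-\Delta_{j-1})$ filter the structure sheaf of $\{t=0\}=\Delta_0+\dots+\Delta_k$. On $\Delta_j$, the divisor $\Delta_0+\dots+\Delta_{j-1}$ is the divisor $\partial$ of the left half. Refining by the powers of $I_j$, we obtain a finite filtration with
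\begin{equation}\label{eq:univ}
\gr\ccO_{\{t=0\}}\simeq\bigoplus_{j=0}^k\ \ccO_{\ffG_j}(-\partial_{\mathrm{left}})\otimes\bigotimes_{j(e)=j}\ \bigoplus_{a=0}^{m_e-1}(L_e\otimes L'_e)^{\otimes a}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:deg}}
Write $M$ for the part of $\RM(W/B)$ with the given discrete data. Let $H$ be relatively ample on $W$. The \emph{size} of a subcurve is the degree on it of $\omega_C(\text{markings})\otimes f^*H^{\otimes3}$. Let $k$ be the size of the whole curve.

\begin{lemma}\label{lem:lift}
The morphism $M\to\ffT$ lifts to $\ffT_k$ in such a way that each singular point is numbered by the size of the part of the curve to its left.
\end{lemma}

\begin{proof}
A component of positive $H$-degree has positive size, and so does a contracted component, by stability. Any other component covers a fibre of a bubble and has nodes over both ends. Its size is therefore non-negative, and is zero only for a trivial cylinder. By stability, the part of the curve in each bubble has positive size. So the proposed numbering is increasing and takes values in $\{0,\dots,k\}$.

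By Lemma \ref{lem:glue}(1), the size of the left part is locally constant on the locus $t_j=0$ of $M\times_\ffT\ffT_k$. Our condition thus defines an open substack of $M\times_\ffT\ffT_k$. It is representable and \'etale over $M$, with one point in each fibre, so it is isomorphic to $M$.
\end{proof}

Pull back \eqref{eq:univ} along this lift. The result is a finite filtration of $\ccO_{\RM(W_0)}$, whose graded pieces are vector bundles on the derived preimages $G_j$ of the $\ffG_j$.

By Lemmas \ref{lem:glue}(1) and \ref{lem:sections}(1), cutting the curve defines an \'etale morphism from $\bigsqcup_jG_j$ to the version of $\bbR G$ without labels. This morphism is an equivalence on $\bbC$-points. Indeed, a glued map is stable exactly when both halves are, and the numbering is determined by the map. It is therefore an isomorphism, and its inverse defines $\gl$. Summing over the integers $a$ in \eqref{eq:univ} amounts to pushing forward from the cover given by the labels. This proves (1).

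The push-forward of $F$ to $B$ is perfect and commutes with base change. Its rank is constant, so $\chi(\RM(W_b),F)=\chi(\RM(W_0),F)$. Now (2) follows from (1). \qed

\begin{remark}
The roles of $Y_1$ and $Y_2$ can be exchanged, so the twist by $\ccO(-\partial)$ may be put on either side.
\end{remark}

\section{Disconnected curves and push-forwards}\label{sec:push}

The connected components of a relative stable map share one expansion of the target, so the stack of disconnected maps is not a product. Let $\RM^{(r)}(Y/D)$ parametrize labelled relative stable maps together with a decomposition $C=C_1\sqcup\dots\sqcup C_r$ into open and closed pieces.

\begin{theorem}\label{thm:product}
There is a proper $S_r$-equivariant morphism
\[
\rho:\RM^{(r)}(Y/D)\to\RM(Y/D)^r
\]
which preserves all evaluations, and preserves the cotangent lines at the markings. For $\delta\in\{0,1\}$ there is an $S_r$-equivariant isomorphism
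\[
\rder\rho_*\,\ccL(-\delta\partial)\simeq\ccL(-\delta\partial)^{\boxtimes r}.
\]
\end{theorem}

We obtain $\rho$ by base change from a composition of two morphisms of classical stacks.

\subsection{Constructions}

\begin{construction}
Let $\ffS$ parametrize expansions of $\ccA^+$ in which each bubble carries a non-empty subset of $\{1,\dots,r\}$, its set of \emph{owners}. When bubbles merge under generization, we take the union of their sets. The stack $\ffS$ is \'etale over $\ffT^+$. Contracting the bubbles not owned by $i$, for each $i$, defines
\[
\tau:\ffS\to(\ffT^+)^r.
\]
\end{construction}

\begin{construction}
Let $\ffR$ parametrize a point of $\ffS$ together with $r$ predeformable maps from curves $C_i$ to its expansion, subject to the following open condition. Over a bubble not owned by $i$, each connected piece of $C_i$ is an unmarked $\bbP^1$ with a single point over each end, and these two points have the same order. We call such a piece a \emph{cylinder}.

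Contracting the cylinders gives curves $\overline C_i$ with maps to the contracted expansions. We check in Lemma \ref{lem:sigma} that these maps are predeformable. So we have a morphism
\[
\sigma:\ffR\to\ffR'\coloneqq(\ffP^+)^r\times_{(\ffT^+)^r}\ffS.
\]
\end{construction}

\subsection{Properties}

\begin{lemma}\label{lem:tau}
The morphism $\tau$ is proper, and $\rder\tau_*\ccO(-\delta\partial)=\ccO(-\delta\partial)^{\boxtimes r}$ for $\delta\in\{0,1\}$.
\end{lemma}

\begin{proof}
Work over the chart $\prod_i\bbA^{k_i}$. The bubbles of the $i$-th expansion correspond to the monomials $t_{i,0}\cdots t_{i,j}$. Giving a common refinement of the $r$ expansions, with no further bubbles, amounts to ordering all these monomials by divisibility. So $\tau$ is the toric morphism obtained by subdividing the orthant according to the order of the corresponding linear forms. Successive differences of these forms are coordinates on each cone. Hence $\tau$ is a proper birational morphism of smooth toric varieties, and $\rder\tau_*\ccO=\ccO$.

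On both the source and the target, the divisor in the statement is the reduced toric boundary. Its ideal is the canonical sheaf, so the case $\delta=1$ follows by Grothendieck duality.
\end{proof}

\begin{lemma}\label{lem:sigma}
The morphism $\sigma$ is well defined, proper and of Deligne--Mumford type. If $0\leq a_p<m_p$ at every contact point, then
\[
\rder\sigma_*\bigotimes_pL_p^{\otimes a_p}=\bigotimes_p\overline L_p^{\otimes a_p},
\]
where $\overline L_p$ is the cotangent line of the contracted curve.
\end{lemma}

\begin{proof}
Consider a cylinder of order $m$ with coordinate $w$, lying between the nodes $uw=q'$ and $w^{-1}v=q''$. By Proposition \ref{prop:local}(1), every deformation of the map has the following form near the cylinder:
\[
x_j=u^m,\qquad y_j=x_{j+1}^{-1}=\epsilon'w^m,\qquad y_{j+1}=\epsilon'\epsilon''v^m.
\]
Here $\epsilon'q'^m=t_j$ and $\epsilon''q''^m=t_{j+1}$. The contraction is the node $uv=q'q''$ with the map $(x_j,y_{j+1})=(u^m,\epsilon'\epsilon''v^m)$, which is predeformable. If the cylinder ends at a contact point, the contracted map is $x_j=u^m$ on a smooth curve. Longer chains are treated one cylinder at a time. Thus $\sigma$ is well defined.

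We now describe the lifts of a family in $\ffR'$, \'etale locally on its base $\Spec R$. The lift is unique away from the special nodes and contact points of the $\overline C_i$.

Let $uv=q$ be a special node of order $m$. Its singular point is refined into $n$ singular points with parameters $t_1,\dots,t_n$, so that $\epsilon q^m=t_1\cdots t_n$. A chain of rational curves inserted at this node is an expansion of the node. It is given by a factorization $q=q_1\cdots q_n$, up to rescalings with product $1$ \cite{ACFW}. By the formulas above, a lift of the map is a choice of units $\epsilon_l$ with $\epsilon_lq_l^m=t_l$ and $\prod\epsilon_l=\epsilon$. We normalize all these units to $1$. The stack of lifts is then
\[
\Bigl[\Spec\frac{R[q_1,\dots,q_n]}{(q_l^m-t_l,\ q_1\cdots q_n-q)}\Big/\ker(\mu_m^n\to\mu_m)\Bigr].
\]
The algebra is the ordinary base change of $\bbC[q_1,\dots,q_n]$ from its ring of invariants $\bbC[q,t_l]/(q^m-t_1\cdots t_n)$. In characteristic zero, invariants commute with base change. So the ring of invariants of our algebra is $R$.

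At a contact point $p$ of order $m$, followed by $n$ new bubbles, the same argument gives the root stack
\[
\bigl[\Spec R[q_1,\dots,q_n]/(q_l^m-t_l)\,\big/\,\mu_m^n\bigr].
\]
The coordinate at $p$ is $u/(q_1\cdots q_n)$, so $L_p=\overline L_p\otimes\ccO(\sum_l\{q_l=0\})$. For $0\leq a<m$, the push-forward of $\ccO(a\sum_l\{q_l=0\})$ is $R$.

The morphism $\sigma$ is locally the fibre product of these quotients over all special nodes and contact points. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
The stack $\ffR$ is \'etale over the stack of $r$ predeformable maps to a common expansion. By Lemma \ref{lem:sections}(2), pulling back sections gives an \'etale morphism
\[
\RM(Y/D)^r\times^h_{(\ffP^+)^r}\ffR\to\RM^{(r)}(Y/D).
\]
It is an equivalence on $\bbC$-points. Indeed, the contracted maps are stable only if $i$ owns exactly those bubbles in which $C_i$ has a component other than a trivial cylinder. With this choice, stability of the whole map says that every bubble has an owner. So the morphism is an isomorphism, and we let $\rho$ be the first projection.

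Since $\ffP^+\to\ffT^+$ is flat, Lemma \ref{lem:tau} also holds for $\ffR'\to(\ffP^+)^r$. Together with Lemma \ref{lem:sigma} and the projection formula, this proves the formula for $\ffR\to(\ffP^+)^r$, on the cover where labels are chosen. The isomorphism is induced by the canonical sections of the exceptional divisors, so it is $S_r$-equivariant. We conclude by derived base change.
\end{proof}

\section{Contact orders and descendants}\label{sec:desc}

Let $Z\subset X$ have codimension $c\geq1$ and normal bundle $N$. We write $E=\bbP(N)$ for the bundle of lines and $P=\bbP(N\oplus\ccO)$ for the completion of $N$. Then $P$ contains $Z$ as the zero section and $E$ at infinity. If $c=1$, then $\tX=X$ and $E=Z$.

\subsection{Constructions}
Put
\[
Z^\flat\coloneqq Z\times\{(r,k):r\geq1,\ 0\leq k<cr\}.
\]
The \emph{weight} of a point of $\Sym Z^\flat$ is the sum of its integers $r$. The weight of a point of $\Sym E^\sharp$ is the sum of its integers $m$. The parts of weight at most $d$ are smooth and proper.

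An \emph{auxiliary marking} is a marking of a new colour, together with a lift of its image to $Z^\flat$, in the sense of derived fibre products. At an auxiliary marking of type $(r,k)$ with cotangent line $L$, we insert
\begin{equation}\label{eq:kappa}
\kappa_{r,k}\coloneqq L^k\otimes\bigotimes_{j=1}^{r-1}\ \bigoplus_{i}{\textstyle\bigwedge}^i(N^\vee\otimes L^{-j})[i].
\end{equation}
Let $\kappa^\boxtimes$ be the product of these complexes over the auxiliary markings.

Fix an input $\bF$ on $X$, and pull it back to $\tX$ and to $P$. For $\delta\in\{0,1\}$ we define three series of correspondences:
\begin{align*}
\sA&:\Sym Z^\flat\to\mathrm{pt},
 &&\sA=\textstyle\sum\ev_*(\bF^\boxtimes\otimes\kappa^\boxtimes)
 &&\text{from }\RM(X),\\
\sR^\delta&:\Sym E^\sharp\to\mathrm{pt},
 &&\sR^\delta=\textstyle\sum\ev_*(\bF^\boxtimes\otimes\ccL(-\delta\partial))
 &&\text{from }\RM(\tX/E),\\
\sC^\delta&:\Sym Z^\flat\to\Sym E^\sharp,
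 &&\sC^\delta=\textstyle\sum\ev_*(\bF^\boxtimes\otimes\kappa^\boxtimes\otimes\ccL(-\delta\partial))
 &&\text{from }\RM(P/E).
\end{align*}
Auxiliary markings are present in $\sA$ and $\sC^\delta$. A map with $\ell$ contact points is counted with the monomial $\lambda^{2g-2+\ell}Q^\beta s^{\bn}$, and these monomials multiply under gluing. The class $\beta$ is pushed forward to $X$ in the first two series and to $Z$ in the third. In bounded weight, the coefficient of each $Q^\beta s^{\bn}$ is a Laurent series in $\lambda$, because the numbers of markings and of non-constant components are bounded. The series $\sC^\delta$ depends only on $(Z,N,\bF|_Z)$.

\begin{lemma}\label{lem:cone}
We have $\sA=\sR^\delta\circ\sC^{1-\delta}$.
\end{lemma}

\begin{proof}
Let $W$ be the blow-up of $X\times\bbA^1$ along $Z\times0$, so that $W_0=\tX\cup_EP$. Pull $\bF$ back to $W$, and require the auxiliary markings to lie on the strict transform of $Z\times\bbA^1$. This strict transform misses $\tX$ and meets $P$ in its zero section.

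The push-forward of $\bF^\boxtimes\otimes\kappa^\boxtimes$ to $\Sym Z^\flat\times\bbA^1$ is perfect. By homotopy invariance, its restrictions to $0$ and $1$ have the same class. The restriction to $1$ gives $\sA$. By Theorem \ref{thm:deg}(1) and base change, the restriction to $0$ gives $\sR^\delta\circ\sC^{1-\delta}$.
\end{proof}

\subsection{One marking and one contact point}
Let $M$ be the part of the moduli space defining $\sC^\delta$ on which the curve is connected of genus $0$, has class $0$ in $Z$, and has one auxiliary marking, one contact point and no other marking. Put
\[
\ccK\coloneqq\ev_*(\kappa\otimes\ccL(-\delta\partial))\quad\text{on }Z^\flat\times E^\sharp.
\]
Let $\ccK_0$ be the kernel of the following functor. Write $k=a+ir$ with $0\leq a<r$ and $0\leq i<c$. The functor sends a complex $G$ on $Z\times\{(r,k)\}$ to $G|_E\otimes\ccO_E(i)$ on $E\times\{(r,a)\}$.

\begin{proposition}\label{prop:jets}
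The kernel $\ccK$ is the associated graded of a finitely filtered kernel $\ccK'$ which vanishes on the components with $m<r$ and equals $\ccK_0$ on those with $m=r$.
\end{proposition}

\begin{proof}
Near the marking, the universal map is a section of the pull-back of $N$, and it vanishes at the marking. Its $(r-1)$-jet is a section of a vector bundle on $M$ with graded pieces $N\otimes L^j$, for $1\leq j<r$. The Koszul complex of this section, tensored with $L^k$, has a filtration with associated graded $\kappa_{r,k}$. We define $\ccK'$ by using this complex in place of $\kappa_{r,k}$. It remains to find the zero locus of the jet.

A point of $M$ is a map from a tree of rational curves to an expansion of a fibre $(\bbP^c,\bbP^{c-1})$, of total degree $m$. For a connected piece of the curve in a bubble, the total contact order on the right equals the total order on the left plus the degree in $\bbP^{c-1}$. So from any special node there is a path, moving only to the right, which ends at the contact point. The curve is a tree with a single contact point. Hence each connected piece, over $\bbP^c$ or over a bubble, has at most one point over its right end.

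Consider the piece over $\bbP^c$ which contains the marking. It has exactly one point over $\bbP^{c-1}$, so it has exactly one non-constant component. It has no contracted components, because a stable contracted tree would need two markings. The map on this piece is therefore a polynomial
\[
f(z)=b_1z+\dots+b_{m'}z^{m'},\qquad b_{m'}\neq0,\quad 1\leq m'\leq m,
\]
with coefficients in $N$ and with the marking at $z=0$. If $m<r$, its $(r-1)$-jet is non-zero, so the Koszul complex is acyclic.

If $m=r$, the jet vanishes only when $f(z)=b_mz^m$. The rest of the curve then has degree zero, so it consists of trivial cylinders. By stability the target is not expanded. At such a point, the pull-back of $T_P(-\log E)$ is an extension of a trivial bundle by $\ccO(m)^{\oplus c}$, so it has no $H^1$. Hence, near the zero locus, $M$ is the smooth stack $[\{(b_1,\dots,b_m):b_m\neq0\}/\Gm]$, and the jet is $(b_1,\dots,b_{m-1})$.

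The zero locus is thus regularly embedded, and it is the $\mu_m$-gerbe over $E$ on which $L^m=\ccO_E(1)$. The cotangent line at the contact point is $L^{-1}$, so we must push forward $L^{k-a}$. The result is $\ccO_E(i)$ if $k=a+im$, and zero if $k\not\equiv a\pmod m$.
\end{proof}

\begin{corollary}\label{cor:sym}
In weight at most $d$, the correspondence $[\Sym\ccK]$ has a right inverse.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:jets}, the class $[\Sym\ccK]=[\Sym\ccK']$ is the sum of $[\Sym\ccK_0]$ and of terms which strictly increase the weight.

After a twist, Beilinson's resolution \cite{Bei} filters the structure sheaf of the diagonal of $E\times_ZE$ with graded pieces $G_i\boxtimes\ccO_E(i)$, for $0\leq i<c$. The $G_i$ define a weight-preserving kernel $\ccG:E^\sharp\to Z^\flat$ such that $\ccK_0\circ\ccG$ is the associated graded of the identity kernel. Hence $[\Sym\ccK_0]\circ[\Sym\ccG]=\id$. It follows that $[\Sym\ccK]\circ[\Sym\ccG]$ is unipotent in weight at most $d$.
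\end{proof}

\subsection{Inversion}

\begin{theorem}\label{thm:corr}
In weight at most $d$, the series $\sC^{1-\delta}$ has a right inverse $\sB^\delta$, which depends only on $(Z,N,\bF|_Z,d)$. If $H$ is ample on $X$ and $\varpi^*H-E$ is nef, then
\[
\sR^\delta=\sA\circ\sB^\delta
\]
in all classes of $H$-degree at most $d$.
\end{theorem}

\begin{proof}
Write $\sC=\sC^{1-\delta}$. Split each curve into the union of the connected components without auxiliary markings and the union of the others. Theorem \ref{thm:product}, for two pieces, gives $\sC=\sU\cdot\sC'$. Here $\sU$ is a series of classes on $\Sym E^\sharp$, the series $\sC'$ counts the curves with an auxiliary marking on every connected component, and the product is push-forward along $\Sym E^\sharp\times\Sym E^\sharp\to\Sym E^\sharp$. Weights add under this product, so it is compatible with truncation at weight $d$.

The series $\sU$ is invertible. Indeed, modulo $Q$, $s$ and the nilpotent ideal of positive weight, it only involves constant maps from unmarked curves. By stability it is then $1+O(\lambda^2)$.

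It remains to find a right inverse of $\sC'$. We may multiply the part with $n$ auxiliary markings by $\lambda^n$, since this is composition with an automorphism. Work modulo $Q$ and $s$. A connected component of genus $g$, with $n\geq1$ auxiliary markings and $\ell$ contact points, now contributes $\lambda^{2g-2+n+\ell}$. If $\ell=0$, the component is contracted, and the exponent is positive by stability. If $\ell\geq1$, the exponent is non-negative, and it is zero only for $(g,n,\ell)=(0,1,1)$.

So $\sC'$ becomes a power series in $\lambda$. Its constant term comes from the curves all of whose connected components have type $(0,1,1)$. By Theorem \ref{thm:product} and its equivariance, this constant term is $[\Sym\ccK]$.

Let $\sB_0$ be the right inverse given by Corollary \ref{cor:sym}. Then $\sC'\circ\sB_0$ is $\id+O(\lambda)$ modulo $Q$ and $s$. We invert it by a geometric series, first in $\lambda$ and then in $Q$ and $s$. No denominators occur, and we obtain $\sB^\delta$.

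Finally, an effective class $\beta_1$ on $\tX$ with $H\cdot\varpi_*\beta_1\leq d$ satisfies $E\cdot\beta_1\leq d$. In $H$-degree at most $d$, the series $\sR^\delta$ is therefore supported in weight at most $d$. Composing Lemma \ref{lem:cone} with $\sB^\delta$ gives the last assertion.
\end{proof}

\begin{remark}
When $Z$ is a point on a curve, the contact condition $(m,a)$ is matched with the descendant $L^a(1-L^{-1})\cdots(1-L^{1-m})$. In cohomology, the single descendant $(m-1)!\,\psi^{m-1}$ plays this role. Using the $m$ classes indexed by $a$ removes the need to divide by $m!$.
\end{remark}

\section{Main theorem}\label{sec:main}

Let $\Theta$ be a series of classes on $\Sym Z^\flat$ of weight at most $d$. Pushing forward $\Theta\otimes\kappa^\boxtimes$ gives a descendant series $\Phi(\Theta)$ on $Z$, with at most $d$ markings. By base change and the projection formula,
\begin{equation}\label{eq:absolute}
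\sA(\Theta)=\sZ(X,\bF\,|\,\Phi(\Theta)).
\end{equation}

\subsection{Blow-ups}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Degenerate $\tX$ to the normal cone of $E$. The special fibre is $\tX\cup_EP'$, where $P'=\bbP(\ccO_E(-1)\oplus\ccO)$. Extend $\varpi^*\bF$ by pull-back, and extend $\jmath_*\bF'$ by push-forward from the strict transform of $E\times\bbA^1$. On the special fibre, this strict transform is the zero section of $P'$. So the markings which carry $\bF'$ lie in $P'$, and $e$ is the intersection number with that zero section.

Let $\Theta_e=\sum\ev_*((\bF,\bF')^\boxtimes\otimes\ccL(-\partial))$ be the series on $\Sym E^\sharp$ obtained from the part of $\RM(P'/E)$ with this intersection number, with curve classes pushed forward to $Z$. The integer $e$, the weight and the class in $Z$ together bound the degree of the curve. So $\Theta_e$ is well defined in weight at most $d$, and it depends only on $(Z,N,\bF|_Z,\bF',e)$.

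By Theorems \ref{thm:deg} and \ref{thm:corr}, in $H$-degree at most $d$ we have
\[
\sZ_e\bigl(\tX,(\varpi^*\bF,\jmath_*\bF')\bigr)=\sR^0(\Theta_e)=\sA(\sB^0\Theta_e).
\]
By \eqref{eq:absolute}, we can take $\Phi=\Phi(\sB^0\Theta_e)$.
\end{proof}

\subsection{Smoothings}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Apply \S\ref{sec:desc} to $D\subset Y_i$, and add a subscript $i$ to the notation. Let $\Delta$ be the push-forward of the structure sheaf along the diagonal of the part of $\Sym D^\sharp$ of weight at most $d$. In $H$-degree at most $d$, Theorem \ref{thm:deg}(2) and base change give
\[
\sZ(W_b,\bF)=(\sR^1_1\boxtimes\sR^0_2)(\Delta).
\]
Theorem \ref{thm:corr} is an identity of correspondences, so it can be applied on each factor without a K\"unneth decomposition of $\Delta$. We obtain
\[
\sZ(W_b,\bF)=(\sA_1\boxtimes\sA_2)(\Theta),\qquad \Theta=(\sB^1_1\boxtimes\sB^0_2)(\Delta).
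\]
Since $N_{D/Y_2}\simeq N_{D/Y_1}^\vee$, the series $\Theta$ depends only on $(D,N_{D/Y_1},\bF|_D,d)$. Moreover $\RM(Y_1\sqcup Y_2)=\RM(Y_1)\times\RM(Y_2)$, so $\sA_1\boxtimes\sA_2$ is the series $\sA$ of $D\sqcup D\subset Y_1\sqcup Y_2$. By \eqref{eq:absolute}, we can take $\Psi=\Phi(\Theta)$.
\end{proof}

\end{document}
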